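# Topological entropy of analytic interval maps is computable in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $n$ binary digits of the topological entropy of a real-analytic interval map can be computed in time polynomial in $n$, uniformly in the map. For these maps, this answers Milnor's question whether entropy can be computed in a reasonable time. The proof rests on complex *a priori* bounds for period doubling which hold at every level and require no assumption on the critical points.

## 1. Introduction

Milnor [Mi] asked whether the entropy of an explicitly given dynamical system can be computed with a prescribed error, and whether this can be done "in a reasonable length of time". We answer the second question for real-analytic maps of an interval. The main result (Theorem 2.2) is an algorithm which finds $n$ digits of the entropy in time polynomial in $n$. The bound is uniform over all maps bounded by a given constant on a given complex neighborhood of the interval, and so it covers all real polynomials of a given degree. To our knowledge, no such bound was known even for the logistic family.

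Computability of the entropy of piecewise monotone maps is shown in [MTr]; see also [GHRS] for the logistic family. Practical algorithms, which follow the critical orbits step by step, were given in [CCE, BK, BST, AG]. For unimodal maps the convergence is exponential in the number of steps [CCE], but the rate degenerates as the entropy tends to zero. This is unavoidable for such methods: the logistic map with entropy $2^{-n}\log2$ shares its first $2^n-1$ kneading symbols with the Feigenbaum map, whose entropy is zero (compare [Ti]).

We overcome this by computing polynomial approximations of successive renormalizations. Renormalization was used to accelerate computations for the Feigenbaum fixed point in [DY, HS]. Here there is no fixed point to rely on, and the algorithm does not know which intervals are periodic. Its success is guaranteed by *a priori* bounds (Theorem 3.3) which remain uniform when critical points collide or leave the real line.

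## 2. Preliminaries

### 2.1. Analytic maps and the model of computation

Let $I=[0,1]$, and let $U_r(X)$ be the open $r$-neighborhood of a set $X$ in $\mathbb C$. Fix $0<\rho\le1$ and $B\ge1$. Denote by $\mathcal F=\mathcal F(\rho,B)$ the set of holomorphic functions $f$ on $U_\rho(I)$ with $|f|\le B$ and $f(I)\subset I$. Unless stated otherwise, constants depend only on $\rho$ and $B$. The letter $C$ denotes such a constant, which may change from line to line.

As usual in computable analysis [Ko], the map $f$ is given by an oracle. Presented with a dyadic $x\in I$ and an integer $b$, the oracle returns a dyadic number within $2^{-b}$ of $f(x)$. The query costs $b$ plus the length of $x$. Time is measured in bit operations.

We use the following polynomial-time procedures [Sch, BPR]:

- linear programming over $\mathbb Q$;
- computing characteristic polynomials, and approximating real roots of rational polynomials;
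- deciding a first-order sentence over $\mathbb R$ with rational coefficients and a fixed number of variables.

### 2.2. Entropy of interval maps

We write $h(g)$ for the topological entropy of a continuous self-map $g$ of a compact interval. Recall that $h(g^k)=kh(g)$. A *lap* is a maximal interval of monotonicity. An *$s$-horseshoe* is a collection of $s$ nondegenerate closed intervals with disjoint interiors, the image of each containing them all. The following facts are standard; see [ALM, Ru].

**(E1)** If $g$ has an $s$-horseshoe, then $h(g)\ge\log s$. If $g$ has $q$ laps, then $h(g)\le\log q$.

**(E2)** (Misiurewicz) If $0<\lambda<h(g)$, then for arbitrarily large $k$ the map $g^k$ has an $s$-horseshoe with pairwise disjoint intervals and $\log s\ge\lambda k$.

**(E3)** ([LMPY] with [BGMY]) If $h(g)<\frac12\log2$ and $y$ is periodic with period greater than $1$, then some point separates the even iterates of $y$ from the odd ones.

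**(E4)** ([MTh]) If $g$ is piecewise strictly monotone and $h(g)=\log\sigma>0$, then there is a non-atomic probability measure $\mu$ such that $\mu(g(L))=\sigma\mu(L)$ for every interval $L$ on which $g$ is monotone.

### 2.3. Distortion and polynomial approximation

Let $J\subset T$ be intervals such that $T\setminus J$ has two components $L_1,L_2$, called the *flanks*. For a diffeomorphism $g$ of $T$, put
$$[T,J]=\frac{|T||J|}{|L_1||L_2|},\qquad \mathcal B(g,T,J)=\frac{[g(T),g(J)]}{[T,J]}.$$
If the Schwarzian derivative $Sg$ is nonpositive, then $\mathcal B\ge1$.

We use the **Koebe principle** [dMvS, §IV.1] in the following form. Suppose that $\mathcal B(g,T^*,J^*)\ge C_0>0$ for all $J^*\subset T^*\subset T$, and that both flanks of $g(J)$ in $g(T)$ have length at least $\tau|g(J)|$. Then the distortion of $g$ on $J$ is bounded in terms of $C_0$ and $\tau$.

We need two results of approximation theory [DL]. **Markov's inequality** states that $\|p'\|\le D^2\|p\|$ on $[-1,1]$ for a polynomial $p$ of degree at most $D$. **Bernstein's theorem** implies that a function which is holomorphic and bounded by $M$ in $U_a([-1,1])$ is within $2Ma^{-1}(1+a)^{-D}$ of such a polynomial on $[-1,1]$.

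**Lemma 2.1.** *Let $V$ be a bounded simply connected domain and $E\subset V$ a compact set, both symmetric about $\mathbb R$, and let $\Lambda\geq1$. There are $d$ and $C$, depending only on $V,E,\Lambda$, with the following property. Every real-symmetric holomorphic $g$ on $V$ with $|g|\le\Lambda$ and $\max_E|g|\ge1$ can be written near $E$ as $g=Pe^u$, where $P$ is a real monic polynomial of degree at most $d$ and $|\operatorname{Re}u|\le C$ on $E$.*

*Proof.* Choose symmetric Jordan domains with $E\subset V_1\Subset V_2\Subset V$. Jensen's formula, in a Riemann coordinate centered at a point $z_0\in E$ with $|g(z_0)|\ge1$, bounds the number of zeros of $g$ in $\overline V_1$. Let $P$ be the monic polynomial with these zeros. Since $|P|$ is bounded below on $\partial V_2$, the quotient $g/P$ is bounded in $V_2$. It has no zeros in $V_1$, and $|g/P|$ is bounded below at $z_0$. Harnack's inequality in $V_1$ completes the proof. ∎

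### 2.4. The computability theorem

**Theorem 2.2.** *For every $\rho$ and $B$ there is an algorithm which, given $n\ge1$ and an oracle for $f\in\mathcal F(\rho,B)$, outputs a rational number $r$ with*
$$h(f)-2^{-n}\le r\le h(f).$$
*It runs in time at most $Cn^\gamma$, where $C=C(\rho,B)$ and $\gamma$ is an absolute constant.*

The polynomials of bounded degree which map $I$ into itself lie in a single class $\mathcal F(1,B)$. Hence we obtain:

**Corollary 2.3.** *In each fixed degree, the entropy of a real polynomial self-map of $I$ is a polynomial-time computable function of its coefficients. In particular, $a\mapsto h(ax(1-x))$ is polynomial-time computable on $[0,4]$.*

We make no claim about the growth of $C$ with the degree. Analyticity cannot be replaced by a bound on finitely many derivatives: an oracle algorithm computes a continuous functional, and entropy is discontinuous in the $C^k$ topology for finite $k$ [MS].

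## 3. Doubling towers

**Definition 3.1.** A *cycle* of period $k$ for $f$ is a family of nondegenerate closed intervals $K_i\subset I$, $i\in\mathbb Z/k$, with disjoint interiors and with $f(K_i)=K_{i+1}$. A *tower of height $m$* consists of cycles $(K_i^j)$ of periods $2^j$, $0\le j\le m$, such that $K_i^{j+1}\subset K_i^j$. The *entropy of the tower* is $2^{-m}h(f^{2^m}|K_0^m)$.

The maps $f^{2^m}|K_i^m$ are factors of each other. So the entropy of a tower does not change when the indices $i$ are shifted.

**Proposition 3.2.** *Let $f:I\to I$ be continuous, and let $0<\varepsilon<h(f)<\infty$. If $m=0$ or $2^mh(f)<\log2$, then $f$ has a tower of height $m$ with entropy at least $h(f)-\varepsilon$.*

*Proof.* By (E2), some iterate $g=f^k$ has a horseshoe of disjoint intervals $L_1<\dots<L_s$ with $\log(s-2)\ge k(h(f)-\varepsilon)$. Choose a periodic point $y$ of $g$ whose itinerary repeats the block consisting of $2^m$ symbols $1$ followed by $2^m$ symbols $s$. The period of $y$ under $f$ is divisible by $2^{m+1}$. For $j\le m$, put
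$$O_i^j=\{f^l(y):l\equiv i \bmod 2^j\},$$
and let $A_i^j$ be the convex hull of this set. Since $f(A_i^j)\supset A_{i+1}^j$, the intervals $f^{2^jl}(A_i^j)$ increase with $l$. Let $K_i^j$ be the closure of their union. It is the smallest closed $f^{2^j}$-invariant interval containing $O_i^j$. We have $f(K_i^j)=K_{i+1}^j$ and $K_i^{j+1}\subset K_i^j$.

To prove that the interiors are disjoint, it suffices to separate $K_i^{j+1}$ from $K_{i+2^j}^{j+1}$ for $j<m$. Put $F=f^{2^j}$ and $H=F^2$, so that $h(H)<\log2$. By (E3), one of the sets $O_i^{j+1}$, $O_{i+2^j}^{j+1}$ lies to the left of the other. Since $F$ interchanges them, it has a fixed point $z$ between them.

Let $a$ be the largest point of the left set. Then $H(a)<a$. Let $z'\in(a,z]$ be the first fixed point of $H$ to the right of $a$, so that $H(t)<t$ on $[a,z')$. Let $w$ be the largest solution of $H(w)=z'$ in $[0,a]$, or $w=0$ if there is none. Then $H\le z'$ on $[w,z']$.

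We also have $H\ge w$ on $[w,z']$. This is trivial if $w=0$. Otherwise, a point $t\in(w,z')$ with $H(t)\le w$ would make $[w,t]$, $[t,z']$ a horseshoe for $H$, contradicting (E1). Thus $[w,z']$ is $H$-invariant and contains $a$. The left one of our two intervals therefore lies in $[0,z]$. By symmetry, the right one lies in $[z,1]$.

Finally, $K_0^m$ contains $y\in L_1$ and $g^{2^m}(y)\in L_s$, so it contains $L_2,\dots,L_{s-1}$. Hence $f^{2^mk}|K_0^m$ has an $(s-2)^{2^m}$-horseshoe, and (E1) gives the bound on the entropy. ∎

The analytic input for the algorithm is the following statement.

**Theorem 3.3 (A priori bounds).** *There are constants $\kappa,\delta\in(0,1)$ and positive integer constants $d,M$ with the following property. Let $n\ge1$, and suppose that $f\in\mathcal F$ has a tower of positive entropy and height $m\le n$. For $j\le m$, put $K=K_0^j$ and $F=f^{2^j}$. Then:*

1. *$|K|\ge\kappa^{n+1}$;*
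2. *$F$ is defined and holomorphic in $U_{\delta|K|/n}(K)$, and $|F'|\le M$ there;*
3. *$F|K$ has at most $2^d$ laps, and $|F(L)|\le M|L|^2/|K|$ for every interval $L\subset K$ which has a turning point of $F$ in its interior.*

The complex bounds of [Su, Sm, CvST] give much more, namely polynomial-like extensions, but only from a level which depends on the map. We need an estimate at all levels and for the whole class. The next section is devoted to its proof.

## 4. A priori bounds

### 4.1. Local estimates

Throughout this section $f\in\mathcal F$ and $h(f)>0$. Then $\max_I|f'|\ge1$. Apply Lemma 2.1 to $f'$ with $V=U_{\rho/2}(I)$ and $E=\overline{U_{\rho/4}(I)}$, and set $\rho_1=\rho/20$. We get
$$f'=Pe^u,\qquad \deg P\le d,\qquad |\operatorname{Re}u|,\ |u'|,\ |u''|\le C\ \text{ on }U_{3\rho_1}(I).\tag{4.1}$$
Let $\mathcal C$ be the set of zeros of $P$, and put $\Delta(X)=\min(1,\operatorname{dist}(X,\mathcal C))$.

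**Lemma 4.1.** *There is a constant $Q\ge1$ such that for every nondegenerate interval $K\subset I$:*

*(a) $|f'(z)|\le Q\,|f(K)|/|K|$ whenever $\operatorname{dist}(z,K)\le\rho_1(|K|+\Delta(K))$;*

*(b) $|f''(z)|\le \dfrac{Q\,|f(K)|}{|K|(|K|+\Delta(K))}$ whenever $\operatorname{dist}(z,K)\le\rho_1|K|/2$;*

*(c) $|f(L)|/|f(K)|\le Q(|L|/|K|)^2$ for every interval $L\subset K$ containing a zero of $f'$.*

*Proof.* Some open subinterval of $K$ of length $|K|/(d+1)$ avoids the real parts of all points of $\mathcal C$. Let $K_*$ be its middle third. For $x\in K_*$ and $\zeta\in\mathcal C$ we have
$$|x-\zeta|\ge\frac{|K|+\Delta(K)}{6(d+1)}.$$
For $z$ as in (a), we have $|z-x|\le2(|K|+\Delta(K))$, and hence $|z-\zeta|\le C|x-\zeta|$. By (4.1), $|f'(z)|\le C|f'(x)|$. Since $|f(K)|\ge|K_*|\min_{K_*}|f'|$, this proves (a). Part (b) follows by Cauchy's estimate, and (c) follows by integrating (b) twice. ∎

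Critical points close to the real line make the Schwarzian derivative large and positive, but only on short intervals. The next lemma uses this. It is in the spirit of Herman's uniform version of Świątek's cross-ratio inequality [He]. Put $I'=[-\rho_1,1+\rho_1]$.

**Lemma 4.2.** *There are a function $v\ge0$ on $I'$ with $\int v\le C$, and a set $\Gamma\subset I'$ of at most $C$ points containing $\partial I'$, with the following property. If a closed interval $T\subset I'$ avoids $\Gamma$, then $f|T$ is a diffeomorphism, and*
$$\mathcal B(f,T^*,J^*)\ge\exp\Big(-\int_Tv\Big)\quad\text{for all }J^*\subset T^*\subset T.$$

*Proof.* By (4.1), with zeros counted with multiplicity,
$$Sf(x)\le\Big(\frac{f''}{f'}\Big)'(x)=u''(x)+\sum_{\zeta\in\mathcal C}\frac{(\operatorname{Im}\zeta)^2-(x-\operatorname{Re}\zeta)^2}{|x-\zeta|^4}.$$
Let $v(x)$ be a large constant plus the sum of $1/|\operatorname{Im}\zeta|$ over those $\zeta$ with $|x-\operatorname{Re}\zeta|<|\operatorname{Im}\zeta|$. Then $Sf\le v^2$ and $\int v\le C$. Let $\Gamma$ consist of $\partial I'$, the zeros of $f'$ in $I'$, the jumps of $v$, and enough further points that $\int v\le1$ over each component of $I'\setminus\Gamma$.

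If $T$ avoids $\Gamma$, then $v$ is constant on $T$ and $v|T|\le1$. Let $x_0$ be the midpoint of $T$, and put $\omega=v/\sqrt2$ and $\psi(x)=\tan\omega(x-x_0)$. Since $S\psi=v^2$, the map $f\circ\psi^{-1}$ has nonpositive Schwarzian derivative. Writing $\operatorname{sinc}t=\sin t/t$, we obtain
$$\mathcal B(f,T^*,J^*)\ge\mathcal B(\psi,T^*,J^*)=\frac{\operatorname{sinc}(\omega|T^*|)\operatorname{sinc}(\omega|J^*|)}{\operatorname{sinc}(\omega|L_1|)\operatorname{sinc}(\omega|L_2|)}\ge\Big(1-\frac{v^2|T|^2}{12}\Big)^2\ge e^{-v|T|}.\qquad∎$$

### 4.2. Real bounds

We now apply the shortest interval argument of Sullivan [Su].

**Proposition 4.3.** *There is a constant $R\ge1$ such that for every cycle $(K_i)$ of period $k$,*
$$|Df^t(x)|\le R\,\frac{|K_{i+t}|}{|K_i|}\qquad\text{for }x\in K_i,\ 0\le t\le k.$$

*Proof.* Label the cycle so that $K_0$ is a shortest interval. Let $T_0$ be obtained from $K_0$ by attaching flanks of length $\rho_1|K_0|$. For $i=-1,\dots,-k$, let $T_i$ be the component of $I'\cap f^{-1}(T_{i+1})$ containing $K_i$.

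No $T_i$ contains an interval of the cycle other than $K_i$. Otherwise a flank of $K_0$ in $T_0$ would contain an interval of the cycle, and the flanks are too short for that. Consequently, each point lies in at most three of the intervals $T_{-1},\dots,T_{-k}$.

Call an index $i<0$ *singular* if $T_i$ meets $\Gamma$, and *regular* otherwise. There are at most $3\#\Gamma$ singular indices. Let $\tau_i$ be the minimum of $\rho_1$ and the ratios $|L|/|K_i|$, where $L$ is a flank of $K_i$ in $T_i$.

For every $i<0$ we have $\tau_i\ge\tau_{i+1}/Q$. Indeed, a flank $L$ with $|L|<\rho_1|K_i|$ does not reach $\partial I'$, so its outer endpoint is mapped to $\partial T_{i+1}$. Thus $|f(L)|\ge\tau_{i+1}|K_{i+1}|$, and Lemma 4.1(a) applies.

Suppose next that $i,\dots,i'-1$ are all regular. Then $f^{i'-i}$ maps $T_i$ diffeomorphically onto $T_{i'}$. By Lemma 4.2, it satisfies the hypothesis of the Koebe principle with $C_0=\exp(-3\int v)$. For either flank $L$ of $K_i$,
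$$\frac{|K_i|}{|L|}\le[T_i,K_i]\le\frac{[T_{i'},K_{i'}]}{C_0}\le\frac{3}{C_0\tau_{i'}^2}.$$
Hence $\tau_i\ge C_0\tau_{i'}^2/3$.

The indices split into boundedly many singular steps and regular runs, so all $\tau_i$ are bounded below by a positive constant. The required estimate now holds along each regular run by the Koebe principle, and at each singular step by Lemma 4.1(a). It therefore holds for all orbit segments with indices in $[-k,0]$. Any segment of length at most $k$ is a concatenation of two such segments. ∎

### 4.3. Proof of Theorem 3.3

*Part 1.* Since the tower has positive entropy, each of its cycles contains a zero of $f'$. In particular, $|f'|\le C|K_0^0|$ on $K_0^0$. As $f(K_0^0)=K_0^0$, this gives $|K_0^0|\ge1/C$.

For $j<m$, put $\varepsilon_i=|K_i^{j+1}|/|K_i^j|$. Applying Proposition 4.3 to the cycle of level $j$, at most twice, gives $\varepsilon_{i'}\le R^2\varepsilon_i$ for all $i,i'$. If $K_i^{j+1}$ contains a zero of $f'$, then Lemma 4.1(c) yields
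$$\varepsilon_i\le R^2\varepsilon_{i+1}\le QR^2\varepsilon_i^2 .$$
Thus all $\varepsilon_{i'}$ are at least $1/(QR^4)$. For a suitable $\kappa$, every interval of the tower therefore has length at least $\lambda=\kappa^{n+1}$.

*Part 2.* Write $K_i=K_i^j$ and $\nu_i=|K_i|/(|K_i|+\Delta(K_i))$. For $x\in K_i$ we have $\lambda+\Delta(x)\le2(|K_i|+\Delta(K_i))$. Since the $K_i$ have disjoint interiors,
$$\sum_{i<2^j}\nu_i\le2\int_I\frac{dx}{\lambda+\Delta(x)}\le Cn.$$

Fix $x\in K_0$ and a nearby $z\in\mathbb C$. Put $x_i=f^i(x)$, $w_i=f^i(z)-x_i$ and $s_i=|w_i|/|K_i|$. As long as $s_i\le\rho_1/2$, Lemma 4.1(b) gives
$$w_{i+1}=f'(x_i)w_i+E_i,\qquad |E_i|\le Q\nu_is_i^2|K_{i+1}|.$$
We have $w_t=Df^t(x)w_0+\sum_{i<t}Df^{t-i-1}(x_{i+1})E_i$. By Proposition 4.3,
$$s_t\le Rs_0+RQ\sum_{i<t}\nu_is_i^2\qquad(t\le2^j).$$
Suppose $s_0\le2\delta/n$, where $\delta$ is a small constant. Induction on $t$ then gives $s_t\le2Rs_0\le\rho_1/2$. Thus $F$ is defined on the disk $|z-x|\le2\delta|K|/n$, where it satisfies $|F(z)-F(x)|\le2R|z-x|$. Cauchy's estimate gives $|F'|\le4R$ on the disk of half the radius.

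*Part 3.* Let $d_i$ be the number of zeros of $f'$ in the interior of $K_i$. The number of laps of $F|K$ is at most $\prod(d_i+1)\le2^d$. If $L$ has a turning point of $F$ in its interior, then some $f^i(L)$ with $i<2^j$ contains a zero of $f'$. Apply Lemma 4.1(c) at this step, and Proposition 4.3 before and after it. This gives $|F(L)|\le QR^3|L|^2/|K|$. ∎

## 5. Computing the renormalizations

From now on we fix $n\ge3$ and set $b=C_*n$. The integer constant $C_*$ is taken large enough to meet the finitely many requirements stated below. Points of $2^{-b}\mathbb Z$ are called *grid points*.

By Bernstein's theorem, there is a constant $C$ such that polynomials of degree $D=Cnb$ approximate the following functions within $2^{-b}$:

- $f$ and $f'$ on $I$, for every $f\in\mathcal F$;
- each map $F$ of Theorem 3.3 on the real $\delta|K|/(2n)$-neighborhood of $K$.

**Definition 5.1.** A *model* of a continuous map $F:I\to I$ is a triple $(J,p,e)$ such that $|F-p|\le e$ on $J$. Here $J\subset I$ is a closed interval with grid endpoints, and $e\ge2^{-b}$ is rational. The function $p$ is given by one rational polynomial of degree at most $D$ on each side of some grid point.

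### 5.1. Fitting polynomials

Let $L$ be an interval with grid endpoints. Divide it into equal parts whose number is the least power of two which is at least $2D^2$. Given dyadic data at the division points, their *fit* is a polynomial of degree at most $D$ which minimizes the maximal deviation from the data. It is found by linear programming. If $L$ is a point, the fit is a constant.

**Lemma 5.2.** *Suppose that $g$ is within $2^{-b}$ of a polynomial $p_*$ of degree at most $D$ on $L$, and that the data are within $e$ of the values of $g$. Then the fit is within $5\cdot2^{-b}+4e$ of $g$ on $L$.*

*Proof.* At the division points, the fit differs from $p_*$ by at most $2(2^{-b}+e)$. By Markov's inequality, the maximum of this difference on $L$ is at most twice as large. ∎

### 5.2. Models of the iterates

Define
$$\eta_j=\frac{\delta\kappa^{n+1}}{4n\,(4M)^j},\qquad e_j=9\,(15+10M)^j\,2^{-b}.$$
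We require $C_*$ to be so large that $4e_n\le\eta_n$.

**Proposition 5.3.** *There is an algorithm which, given $f\in\mathcal F$ and a grid point $x\in I$, constructs in time polynomial in $n$ models $(J_j,p_j,e_j)$ of $f^{2^j}$ for $j=0,1,\dots$, stopping at some $j\le n$. If $f$ has a tower of positive entropy and height $m\le n$, and $\operatorname{dist}(x,K_0^m)\le\eta_n$, then the algorithm reaches $j=m$, and $J_m\supset K_0^m$.*

*Proof.* Write $F_j=f^{2^j}$. Let $J_0=I$, and let $p_0$ be the fit of the oracle values of $f$. By Lemma 5.2, $(J_0,p_0,e_0)$ is a model of $f$.

Suppose that the model of level $j$ has been constructed, with $x\in J_j$. Let $\operatorname{pr}$ be the nearest point projection onto $J_j$. For a grid point $x'\in J_j$ with $x'\ge x$, let $\tilde p$ be the fit on $[x,x']$ of the values of $p_j\circ\operatorname{pr}\circ p_j$, rounded to the grid. We say that $x'$ *passes* if the following sentence is true:

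> For all $y\in[x,x']$ and $u\in I$ with $|u-p_j(y)|\le e_j$, we have $u\in J_j$ and $|p_j(u)-\tilde p(y)|\le e_{j+1}-e_j$.

This sentence has two variables, so it can be decided in polynomial time. If $x'$ passes, then taking $u=F_j(y)$ shows that $|F_{j+1}-\tilde p|\le e_{j+1}$ on $[x,x']$.

If $x$ does not pass, we stop. Otherwise we find by bisection a passing $x'$ such that $x'+2^{-b}$ either does not pass or lies outside $J_j$. We do the same to the left of $x$. The two intervals and the two fits form a model of $F_{j+1}$. All data are rounded to $O(b)$ digits before fitting, so the sizes of the coefficients do not grow from level to level. This proves the first assertion.

Now suppose that a tower is given as in the statement. Let $X_j$ be the smallest interval with grid endpoints which contains all points of $I$ within $\eta_j$ of $K_0^j$. Then $x\in X_{j+1}\subset X_j$ for $j<m$, and $X_j$ lies within $2\eta_j$ of $K_0^j$. We prove by induction that $J_j\supset X_j$. This is clear for $j=0$.

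Let $y\in X_{j+1}$, and let $u\in I$ satisfy $|u-p_j(y)|\le e_j$. By Theorem 3.3(2), the point $F_j(y)$ lies within $2M\eta_{j+1}=\eta_j/2$ of $K_0^j$. Also $|u-F_j(y)|\le2e_j\le\eta_j/2$. Hence $u\in X_j\subset J_j$, and
$$|p_j(u)-F_{j+1}(y)|\le(1+2M)e_j.\tag{5.1}$$
This applies in particular to $u=\operatorname{pr}(p_j(y))$. So if $x'\in X_{j+1}$, the rounded data are within $(2+2M)e_j$ of $F_{j+1}$. By Lemma 5.2 and the choice of $D$,
$$|\tilde p-F_{j+1}|\le(13+8M)e_j\quad\text{on }[x,x'].$$
Together with (5.1), this shows that $x'$ passes. Thus every grid point of $X_{j+1}$ passes, and the bisections cannot end before reaching the endpoints of $X_{j+1}$. ∎

### 5.3. Base points

**Lemma 5.4.** *In time polynomial in $n$ one can compute a list of at most $2D$ grid points in $I$ with the following property. If $h(f)>0$, then every zero of $f'$ in $I$ is within $\eta_n$ of a point of the list.*

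*Proof.* Difference quotients give the values of $f'$ with error $C2^{-b}$. By Lemma 5.2, their fit $g$ is within $\theta=C2^{-b}$ of $f'$ on $I$. For each root in $I$ of each nonzero polynomial among $g\pm\theta$, put in the list a grid point of $I$ within $2^{-b}$ of that root.

Suppose $h(f)>0$ and $f'(c)=0$. Let $L$ be the component of $\{y\in I:|g(y)|\le\theta\}$ containing $c$. On $L$ we have $|f'|\le2\theta<1$. Thus $L\ne I$, and one of its endpoints is a root of $g-\theta$ or $g+\theta$. By (4.1), every point of $L$ is within $(C\theta)^{1/d}$ of $\mathcal C$, so $|L|\le2d(C\theta)^{1/d}$. For large $C_*$ we get $|L|+2^{-b}\le\eta_n$. ∎

## 6. Computing the entropy of a renormalization

### 6.1. The graph of a model

To a model $(J,p,e)$ of $F$ and an integer $N$ we associate a finite directed graph. It is a truncated and rounded version of Hofbauer's tower [Ho].

**Windows.** Say that $p$ is *almost monotone* on an interval, with sign $s=\pm1$, if
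$$s\,(p(y')-p(y))\ge-2e\quad\text{for all }y\le y'\text{ in that interval.}$$
This holds whenever $p$ or $F$ is monotone there.

Starting from $z=\min J$, let $z'\in J$ be the largest grid point such that $p$ is almost monotone on $[z,z']$. Call $Z=[z,z']$ a *window*, and record a sign for it. Then repeat the procedure from $z'+2^{-b}$, until $J$ is exhausted. Each $z'$ is found by bisection, deciding sentences in two variables.

For every window except the last,
$$\text{neither }p\text{ nor }F\text{ is monotone on }Z^+=[z,z'+2^{-b}].\tag{6.1}$$
The intervals $Z^+$ have disjoint interiors, so there are $O(D)$ windows.

**Successors.** A *marked point* is a pair $(u,\iota)$ with $u\in\mathbb R$ and $\iota=\pm1$. We always mark the left endpoint of an interval with $+1$ and the right endpoint with $-1$.

Suppose that $u$ lies in a window of sign $s$. The *successor* of $(u,\iota)$ is $(u^*,\iota^*)$, where $\iota^*=s\iota$, and $u^*$ is obtained by rounding $p(u)+\iota^*e$ to the grid in the direction $\iota^*$. Thus
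$$0\le\iota^*(u^*-F(u))\le3e.\tag{6.2}$$

If a closed interval $Y$ lies in a window, the successors of its endpoints have the form $(w,+1)$ and $(w',-1)$. Put $Y^*=[w,w']$ if $w<w'$, and $Y^*=\emptyset$ otherwise. By (6.2) and the intermediate value theorem, $Y^*\subset F(Y)$.

**The graph.** Let $\mathcal P$ consist of the marked endpoints of the windows and their first $N$ successors, as far as these are defined. A *vertex* is a nondegenerate interval which lies in a window and has both marked endpoints in $\mathcal P$. There is an edge $Y\to Y'$ if $Y'=Y^*\cap Z$ for some window $Z$.

The graph has $O(D^2N^2)$ vertices and is computable in polynomial time. Let $\varrho$ be the spectral radius of its adjacency matrix, with $\varrho=0$ for the empty graph.

**Lemma 6.1.** *For every model of $F$ we have $\varrho\le e^{h(F)}$.*

*Proof.* For each path $Y_0\to\dots\to Y_l$ there is a point $y$ with $F^i(y)\in Y_i$ for all $i$. Distinct paths from the same vertex visit distinct sequences of windows. Distinct windows are at least $2^{-b}$ apart, so the corresponding points form an $(l+1,2^{-b-1})$-separated set. ∎

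For the renormalizations that matter, this bound is almost sharp.

**Proposition 6.2.** *There are integer constants $C_1,C_2$ with the following property. Let $f\in\mathcal F$ have a tower of height $m\le n$. Put $F=f^{2^m}$ and $K=K_0^m$, and suppose that $h(F|K)=\log\sigma$ with $\sigma\ge5/4$. If $(J,p,e)$ is a model of $F$ with $J\supset K$ and $e\le2^{-C_2n}$, and if $N=C_1n$, then*
$$\varrho\ge\frac{\sigma}{1+2^{-n}}.$$

The proof occupies the rest of this section. Let $q=2^d$, and let $\mu$ be the measure given by (E4) for $F|K$. By Theorem 3.3(3) and (E1), $\sigma\le q$.

### 6.2. Regularity of the measure

The following estimate is a uniform version of the one behind the Hölder continuity of entropy for unimodal maps (cf. [Gu, DM]).

**Lemma 6.3.** *There are constants $C$ and $\beta>0$ such that $\mu(L)\le C(|L|/|K|)^\beta$ for every interval $L\subset K$.*

*Proof.* Rescale so that $|K|=1$. Choose $\beta>0$ with $\theta=\frac45M^\beta<1$, and $\delta_1>0$ with $q\delta_1^\beta\le1$. For a nondegenerate interval $L$, put $\psi(L)=\mu(L)/|L|^\beta$. We claim that
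$$\psi(L)\le\theta\,\psi(F(L))\qquad\text{if }|L|\le\delta_1.$$
If $F$ is monotone on $L$, this follows from $\mu(F(L))=\sigma\mu(L)$ and $|F(L)|\le M|L|$. Otherwise it follows from $\mu(L)\le q\sigma^{-1}\mu(F(L))$ and $|F(L)|\le M|L|^2$.

Consequently $\psi(L)\le\delta_1^{-\beta}$ whenever some $F^l(L)$, $l\ge0$, is longer than $\delta_1$. Suppose that this never happens, and that $\mu(L)>0$. Then $\psi(F^l(L))\to\infty$. Hence $|F^l(L)|\to0$, and the positive numbers $\mu(F^l(L))$ tend to zero.

This is impossible. Indeed, $\sigma^4>2$, and a sufficiently short interval contains at most one turning point of $F^4$. So $F^4$ increases the measure of such an interval. ∎

### 6.3. Small holes

For $W\subset K$ and $l\ge0$, define
$$\varphi_l(y)=\#\{x\in K:\ F^l(x)=y,\ \ F^i(x)\in W\text{ for }0\le i<l\}.$$
Hölder continuity of entropy with respect to holes is studied in [BR]. We need an estimate which is uniform in the map and in the position of the holes. We obtain it from a determinant identity of the type introduced in [MTh].

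**Lemma 6.4.** *There is a constant $C_3$ with the following property. Let $W\subset K$ be a union of at most $3q+3$ disjoint closed intervals, on each of which $F$ is monotone. If $\mu(K\setminus W)\le2^{-C_3n}$, then*
$$\limsup_{l\to\infty}\,(\sup\varphi_l)^{1/l}\ge\frac{\sigma}{1+2^{-n}}.$$

*Proof.* We may discard the degenerate components of $W$. Suppose that the conclusion fails. Then
$$\Phi(y,t)=\sum_{l\ge0}\varphi_l(y)t^l$$
converges uniformly for $|t|\le t_1=(1+2^{-n})/\sigma$. Note that $t_1\le0.9$.

By the defining property of $\mu$, we have $\int\varphi_{l+1}\,d\mu=\sigma\int_W\varphi_l\,d\mu$. Dividing by $\sigma^{l+1}$ and summing over $l$ gives
$$1=\int_{K\setminus W}\Phi(y,1/\sigma)\,d\mu(y).\tag{6.3}$$
It therefore suffices to show that $\Phi(y,1/\sigma)\le2^{Cn}$ for $\mu$-almost every $y$, with $C$ independent of $C_3$.

Regard $\varphi_l$ as a step function on $\mathbb R$, vanishing outside $K$. Its derivative $\varphi_l'$ is a finite combination of Dirac masses. Let $E$ be the set of endpoints of the components of $W$. For $w\in E$, let $\varphi_l(w)$ now denote the limit from inside the component.

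Define a linear operator $\mathcal T$ on combinations of Dirac masses as follows. If $y$ is interior to a component of $W$, then $\mathcal T\delta_y=\pm\delta_{F(y)}$, according to the orientation of $F$ there. Otherwise $\mathcal T\delta_y=0$. Then
$$\varphi_{l+1}'=\mathcal T\varphi_l'+\sum_{w\in E}\pm\varphi_l(w)\,\delta_{F(w)},$$
with signs independent of $l$, and $\varphi_0'=\delta_{\min K}-\delta_{\max K}$.

Iterate this relation and integrate from $-\infty$. Each power of $\mathcal T$ sends a Dirac mass to a signed Dirac mass or to zero. So for either one-sided limit at any point $y$,
$$\Phi(y,t)=a_0(y,t)+\sum_{w\in E}a_w(y,t)\,\Phi(w,t),\tag{6.4}$$
where $a_0$ and $a_w$ are power series in $t$ with coefficients in $[-2,2]$, and $a_w(y,0)=0$.

Taking $y\in E$ in (6.4) gives a linear system of bounded size for the functions $\Phi(w,t)$. Its determinant $\mathcal D(t)$ satisfies $\mathcal D(0)=1$. The determinant and the numerators in Cramer's rule are bounded by a constant on $|t|<0.95$. By Lemma 2.1, $|\mathcal D|\ge|P_1|/C$ on $|t|\le0.9$, where $P_1$ is a monic polynomial of bounded degree.

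The interval $[1/\sigma,t_1]$ has length at least $2^{-n}/q$. It thus contains a point $t$ at distance at least $2^{-n}/C$ from all zeros of $P_1$, and there $|\mathcal D(t)|\ge2^{-Cn}$. Since the coefficients of $\Phi$ are nonnegative, Cramer's rule gives
$$\Phi(w,1/\sigma)\le\Phi(w,t)\le2^{Cn}\qquad(w\in E).$$
By (6.4), a bound of the same form holds for $\Phi(y,1/\sigma)$ outside a countable set. For large $C_3$ this contradicts (6.3). ∎

### 6.4. Proof of Proposition 6.2

Let $S\subset K$ consist of the endpoints of $K$, the turning points of $F|K$, and the endpoints of windows which lie in $K$. By (6.1), at most $q-1$ of the intervals $Z^+$ lie in $K$. At most two other windows have an endpoint in $K$. Hence $\#S\le3q+3$.

Put
$$\varepsilon=\frac{2^{-C_3n}}{6q+6},\qquad \xi=\frac{\varepsilon}{8(2q+1)}.$$
Choose $C_1$ so that $(9/8)^N\varepsilon>1$. By Lemma 6.3 and Theorem 3.3(1), we can choose $C_2$ so that every interval in $K$ of length at most $4e$ has measure at most $\xi$.

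Let $\pi$ be the distribution function of $\mu$, and call $|\pi(y)-\pi(y')|$ the *$\mu$-distance* between $y$ and $y'$. Let $W$ be the set of points of $K$ at $\mu$-distance at least $\varepsilon$ from $S$. It satisfies the hypotheses of Lemma 6.4. Each of its components lies in a window, because the gaps between windows have measure at most $\xi<\varepsilon$.

Let $Z$ be a window of sign $s$, and let $y\le y'$ be points of $Z\cap K$. Split $[y,y']$ into at most $q$ intervals of monotonicity of $F$. If the orientation on one of them is $-s$, then its image has length at most $4e$, and so has measure at most $\xi$. Therefore
$$s\,\big(\pi(F(y'))-\pi(F(y))\big)\ge\sigma\,\big(\pi(y')-\pi(y)\big)-2q\xi.\tag{6.5}$$

In particular, $F$ is injective on $W\cap Z$. Indeed, $F$ is strictly monotone on each component of $W$, and distinct components are at $\mu$-distance at least $2\varepsilon$. It follows that the preimages counted by $\varphi_l(y)$ visit pairwise distinct sequences of windows.

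Consider an orbit segment $y_0,\dots,y_{l-1}$ in $W$, and let $Z_i$ be the window containing $y_i$. Define
$$Y_0=Z_0\cap K,\qquad Y_{i+1}=Y_i^*\cap Z_{i+1}.$$
The endpoints of $Y_0$ are given *age* $0$. An endpoint of $Y_{i+1}$ is given age $0$ if it is an endpoint of $Z_{i+1}$. Otherwise it is the successor of an endpoint of $Y_i$, and its age is one more than the age of that endpoint.

**Claim.** *The interval $Y_i$ lies in $K$ and contains $y_i$ in its interior. An endpoint of $Y_i$ of age $a$ is at $\mu$-distance at least $(9/8)^a\varepsilon$ from $y_i$.*

For $i=0$ this holds because the endpoints of $Y_0$ belong to $S$. Suppose that it holds for $i$. Let $(u,\iota)$ be a marked endpoint of $Y_i$, at $\mu$-distance $r\ge\varepsilon$ from $y_i$. By (6.5),
$$\iota^*\big(\pi(y_{i+1})-\pi(F(u))\big)\ge\sigma r-2q\xi>\xi.$$
So the interval between $F(u)$ and $y_{i+1}$ is longer than $4e$. By (6.2) it contains $u^*$, and the $\mu$-distance from $u^*$ to $y_{i+1}$ is at least
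$$\sigma r-(2q+1)\xi\ge\tfrac98r.$$
Thus $Y_i^*\subset K$, and $y_{i+1}$ is interior to $Y_i^*$. Any new endpoint created by intersecting with $Z_{i+1}$ belongs to $S$, and so is at $\mu$-distance at least $\varepsilon$ from $y_{i+1}$. This proves the Claim.

Since $\mu(K)=1$, all ages are less than $N$. For $i\ge N$, both endpoints of $Y_i$ therefore descend from endpoints of windows in fewer than $N$ steps. Hence $Y_N\to\dots\to Y_{l-1}$ is a path in the graph, and this path determines $Z_N,\dots,Z_{l-1}$.

It follows that $\sup\varphi_l$ is at most the number of paths of length $l-1-N$, multiplied by a factor independent of $l$. Thus $\limsup(\sup\varphi_l)^{1/l}\le\varrho$, and Lemma 6.4 completes the proof. ∎

## 7. Proof of Theorem 2.2

We describe an algorithm with error at most $4\cdot2^{-n}$ for $n\ge3$. The theorem follows on replacing $n$ by $n+2$. Our last requirement on $C_*$ is that $e_n\le2^{-C_2n}$.

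1. Compute the list of base points of Lemma 5.4.
2. For each base point $x$, construct the models of $f^{2^j}$ given by Proposition 5.3.
3. For each of these models, construct its graph with $N=C_1n$. Let $\varrho_{x,j}$ be its spectral radius, which is the largest real root of the characteristic polynomial. Compute a rational lower approximation of $2^{-j}\log\max(1,\varrho_{x,j})$ with error at most $2^{-n}$.
4. Output the maximum $r$ of these numbers and $0$.

We have $b,N\le Cn$ and $D\le Cn^2$. Each step uses polynomially many calls to the procedures of §2.1, on inputs of polynomial size, and the degrees of all these polynomial bounds are absolute. So the running time is at most $Cn^\gamma$.

By Lemma 6.1, $0\le r\le h(f)$ in all cases. If $h(f)\le4\cdot2^{-n}$, we are done.

Suppose that $h(f)>4\cdot2^{-n}$. If $h(f)\ge\log2$, put $m=0$. Otherwise choose $m$ so that
$$\tfrac12\log2\le2^mh(f)<\log2.$$
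In both cases $m\le n$. By Proposition 3.2, there is a tower of height $m$ whose entropy is at least $h(f)-2^{-n}\ge\frac34h(f)$. For this tower,
$$\sigma=\exp h(f^{2^m}|K_0^m)\ge2^{3/8}>\tfrac54.$$

Since its entropy is positive, some interval of level $m$ contains a zero of $f'$. After shifting the indices, we may assume that this interval is $K_0^m$. By Lemma 5.4, some base point $x$ lies within $\eta_n$ of it. For this $x$, Proposition 5.3 produces a model of $f^{2^m}$ whose domain contains $K_0^m$. Proposition 6.2 now gives
$$2^{-m}\log\varrho_{x,m}\ge2^{-m}\log\sigma-2^{-n}\ge h(f)-2\cdot2^{-n}.$$
Hence $r\ge h(f)-3\cdot2^{-n}$. ∎
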